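\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bG}{\bar{G}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}

\begin{center}
\large Crystallographic actions on affine homogeneous spaces\\ with almost reductive isotropy
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract:}\end{center}
The Auslander conjecture, in the general form proposed by Tomanov, asserts that a group acting properly discontinuously and cocompactly on $G/G_0$ is virtually polycyclic whenever $G_0$ contains a maximal reductive subgroup of the real algebraic group $G$. We prove it for Zariski dense subgroups of $G$ when the unipotent radicals of $G$ and $G_0$ commute modulo a central line. There is no restriction on the dimension or on the semisimple part of $G$. In particular, a closed complete affine or NIL-affine manifold has virtually polycyclic fundamental group if its linear holonomy is completely reducible modulo a fixed central vector. The proof compares the number of translates of a fundamental domain needed to cover a large box with the growth allowed by proper discontinuity. The conjecture in full generality is not settled here.

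\tableofcontents

\section{Introduction}

A group $\Gamma$ of transformations of a manifold $X$ is called \emph{crystallographic} if it acts properly discontinuously with compact quotient. By Bieberbach's theorem, a crystallographic group of isometries of $\R^n$ is virtually abelian. For affine transformations there are more examples, such as $\mathbb{Z}^2\rtimes_A\mathbb{Z}$ acting on $\R^3$ for a hyperbolic matrix $A\in \mathrm{SL}_2(\mathbb{Z})$. The Auslander conjecture \cite{Aus} states that every crystallographic subgroup of $\Aff(\R^n)$ is virtually polycyclic. Compactness of the quotient is essential, since Margulis \cite{Mar} found proper affine actions of free groups on $\R^3$.

The conjecture was proved for $n\le 3$ by Fried and Goldman \cite{FG} and for $n\le 6$ by Abels, Margulis and Soifer \cite{AMS6}. In arbitrary dimension it is known when the linear part preserves a quadratic form of index one \cite{GK} or two \cite{AMS2}, and when the simple factors of its Zariski closure have real rank at most one (see \cite{GM,Tom}). Burde, Dekimpe and Deschamps \cite{BDD} extended the question to \emph{NIL-affine} actions, that is, to subgroups of $\Aff(N)=N\rtimes\mathrm{Aut}(N)$ for a simply connected nilpotent Lie group $N$. They settled it for $\dim N\le5$, and Dekimpe and Petrosyan \cite{DP} did so for $\dim N=6$.

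Both questions are contained in a conjecture of Tomanov \cite{Tom}. Let $G$ be a real linear algebraic group with unipotent radical $U$. Let $G_0$ be an algebraic subgroup containing a maximal reductive subgroup $H$, and put $U_0=U\cap G_0$. Thus
$$G=U\rtimes H,\qquad G_0=U_0\rtimes H,\qquad X=G/G_0=U/U_0 .$$
The conjecture is that any subgroup $\Gamma\subset G$ which is crystallographic on $X$ is virtually polycyclic. It is known when the simple factors of $G$ have real rank at most one, and when $\dim X\le 4$ \cite{Tom,DP}. Our main result requires neither condition.

\begin{theorem}\label{main}
Let $\Gamma$ be a Zariski dense subgroup of $G$ which is crystallographic on $X$. Suppose that $[U,U_0]\subset Z$ for a connected subgroup $Z\subset U$ which is central in $G$ and has dimension at most one. Then $\Gamma$ is virtually polycyclic.
\end{theorem}

For affine and NIL-affine actions the hypothesis can be checked on the linear part.

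\begin{corollary}\label{cor}
Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\fn$, for instance $N=\R^n$, and let $\Gamma\subset\Aff(N)$ be crystallographic. Suppose that the linear part of $\Gamma$ fixes a central vector $e\in\fn$, possibly zero, and acts completely reducibly on $\fn/\R e$. Then $\Gamma$ is virtually polycyclic.
\end{corollary}

The line $\R e$ need not have an invariant complement, so the linear part may have a unipotent radical of dimension $\dim N-1$.

Let us outline the proof. A standard reduction allows us to assume that the linear part of $\Gamma$ is faithful and discrete. Write $e^{-\varphi(\gamma)}$ for the product of the contracting singular values of $\gamma$. Proper discontinuity bounds the sum of $e^{-\varphi}$ over the distinct words of length $k$ in a transverse alphabet by a polynomial in $k$. Cocompactness provides a large alphabet, formed by the translates of a fundamental domain which cover a box of radius $R$. These two facts nearly balance each other. We then insert before each letter a prefix which contracts the box in at least one direction. Discreteness of the linear part allows the prefix to be recovered from the product, and this gains a power of $R$, which is impossible.

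Several ingredients are borrowed. Elements are made transverse with the help of a fixed finite set, as in the work of Abels, Margulis and Soifer \cite{AMSprox} and Benoist \cite{Ben}. Counting transverse products in a discrete group is due to Quint \cite{Qui}; see \cite{Ske} for semigroups of large growth. Passing to words of length $k\to\infty$ is the usual proof of the Kraft--McMillan inequality \cite{Kar}.

Section \ref{secred} carries out the reduction and extracts from cocompactness the covering property that we use. In section \ref{secsemi} we place the covering elements in a semigroup of mutually transverse elements. Section \ref{seccount} contains the counting estimates. In section \ref{secproof} we prove Theorem \ref{main} and Corollary \ref{cor} and give examples.

\section{Reduction to a discrete linear part}\label{secred}

We write $L:G\to H$ for the projection and $o\in X$ for the base point. We shall often use that the $\Gamma$-translates of a compact subset of $X$ have bounded multiplicity.

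\subsection{Removing the radical}

When $G$ is Zariski connected, let $S$ be the adjoint group of $H$. The next statement occupies the rest of the paper.

\begin{proposition}\label{core}
Under the hypotheses of Theorem \ref{main}, suppose that $G$ is Zariski connected and acts faithfully on $X$, and that $\Gamma\to S$ is injective with discrete image. Then $X$ is a point.
\end{proposition}

\begin{proof}[Proposition \ref{core} implies Theorem \ref{main}]
We argue by induction on $\dim G$. After passing to a subgroup of finite index, $G$ is Zariski connected. The kernel of the action meets $\Gamma$ in a finite group, and the hypothesis on $[U,U_0]$ passes to quotients. So we may suppose that $G$ acts faithfully.

If $\Gamma\cap U\neq1$, its Zariski closure $U_1$ is normal in $G$ and contains $\Gamma\cap U$ as a cocompact lattice \cite[Chapter II]{Rag}. Then $\Gamma/(\Gamma\cap U)\subset G/U_1$ is crystallographic on $U/U_0U_1$. As $\Gamma\cap U$ is finitely generated and nilpotent, we conclude by induction.

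Suppose that $\Gamma\cap U=1$, and let $\gamma$ lie in the kernel of $\Gamma\to S$. Then $[\gamma,\Gamma]\subset\Gamma\cap U$, so $\gamma$ is central in $G$. Its semisimple part is central, hence lies in $H$, fixes $o$, and acts trivially on $X$. Therefore $\gamma$ is unipotent and central, so $\gamma\in\Gamma\cap U=1$. By a theorem of Auslander \cite[Theorem 8.24]{Rag}, the closure of the image of a discrete group modulo a closed connected solvable normal subgroup has solvable identity component. In $S$ this component is normalised by a Zariski dense subgroup, so it is trivial. Proposition \ref{core} now shows that $X$ is a point, and $\Gamma$ is finite.
\end{proof}

From now on we assume the hypotheses of Proposition \ref{core}, and we suppose that $X$ is not a point. Then $\Gamma$ is infinite and $S$ is not compact.

\subsection{Boxes}\label{boxes}

The subgroup $ZU_0$ is normal in $G$, and $Z\cap U_0=1$ by faithfulness. Put
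$$N=U/ZU_0,\qquad \bG=N\rtimes H .$$
The group $\Gamma$ embeds in $\bG$ and acts on $N$ by NIL-affine maps. This action need not be proper.

Choose an $H$-invariant complement $\fn_i$ to the $(i+1)$-th term of the lower central series of $\fn$ in the $i$-th. Fix a maximal compact subgroup $K\subset H$ and a $K$-invariant norm on $\fn$. For $R\ge1$ define
$$B_R=\exp\Big\{\sum_i x_i \ \Big|\ x_i\in\fn_i,\ |x_i|\le R^i\Big\}.$$
The Haar measure of $B_R$ is proportional to $R^Q$, where $Q=\sum_i i\dim\fn_i$.

The linear map which multiplies $\fn_i$ by $R^{-i}$ commutes with $H$. By the Campbell--Hausdorff formula it transports the law of $N$ to a law whose coefficients are polynomials in $1/R$. We call this the \emph{law at scale $R$}. These laws form a compact family for $R\in[1,\infty]$. We say that $g=uL(g)\in\bG$ is $O(R)$ if $u\in B_{CR}$ and $L(g)$ stays in a compact set. Products and inverses of such elements are $O(R)$. Here and below, the constants $C$ and those implied by $O$ and $\ll$ do not depend on $R$.

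\subsection{The central line}

Choose an $H$-equivariant linear section $\xi\mapsto\tilde\xi$ from $\fn$ to the Lie algebra of $U$, and put $\tilde x=\exp\tilde\xi$ for $x=\exp\xi$. We identify $Z$ with $\R$ or $0$, and $N\times Z$ with $X$ by $(x,t)\mapsto \tilde x\,t\cdot o$. Since $Z$ is central,
$$\gamma(x,t)=(\gamma x,\ t+f_\gamma(x))$$
for a function $f_\gamma:N\to Z$. The product measure is $U$-invariant, and $h\in H$ acts by $(x,t)\mapsto(hx,t)$.

The component of $\gamma$ in $U_0$ can be arbitrarily large, and it shears the fibres. The following lemma shows that the shear is controlled by the height.

\begin{lemma}\label{shear}
For every compact set $Y\subset N$ there is $T_0$ such that, for all $\gamma\in\Gamma$ and $y,y'\in Y\cap\gamma^{-1}Y$,
$$|f_\gamma(y')|\le 2|f_\gamma(y)|+T_0 .$$
\end{lemma}

\begin{proof}
Write $y'=y\exp\xi$, $h=L(\gamma)$ and $t=f_\gamma(y)$. For $s\in[-1,1]$ put $y_s=y\exp(s\xi)$, so that $\gamma y_s=(\gamma y)\exp(sh\xi)$. Both $\xi$ and $h\xi$ are bounded in terms of $Y$. Hence so are $y_s$ and $\gamma y_s$.

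In $G$ we have $\gamma\tilde y=\widetilde{\gamma y}\,t\,u_0h$ for some $u_0\in U_0$. The commutator with $u_0$ is a homomorphism $U\to Z$. So there is $c\in Z$ such that
$$\gamma\,\tilde y\exp(s\tilde\xi)\cdot o=\widetilde{\gamma y}\,\exp(sh\tilde\xi)\,(t+sc)\cdot o .$$
Thus $f_\gamma(y_s)=t+sc+O_Y(1)$. If $|c|\le|t|$, we take $s=1$. Otherwise we take $s=-t/c$, and we see that $\gamma$ sends a point of a fixed compact subset of $X$ into another fixed compact subset. This leaves finitely many $\gamma$, for which we increase $T_0$.
\end{proof}

\begin{proposition}\label{cover}
There is a compact set $D\subset N$ and, for every large $R$, a finite set $\cA_R\subset\Gamma$ and a number $m_R\ge1$ with the following properties.
\begin{itemize}
\item[$\mathrm{(i)}$] Each $\gamma D$ with $\gamma\in\cA_R$ meets $B_R$, and $\sum_{\gamma\in\cA_R}\vol(\gamma D\cap B_R)\gg m_RR^Q$.
\item[$\mathrm{(ii)}$] If $D'\subset N$ is compact and $R$ is large, each point of $B_{R^2}$ lies in $O_{D'}(m_R)$ of the sets $\gamma D'$ with $\gamma\in\cA_R$.
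\end{itemize}
\end{proposition}

\begin{proof}
Let $I_T=\{t\in Z\mid |t|\le T\}$, which has measure one if $Z=0$. Choose $D$ and $T_1\ge1$ with $\Gamma(D\times I_{T_1})=X$. Given $R$, take $T\ge T_1$ larger than the constant of Lemma \ref{shear} for $Y=B_{R^2}$. Let $m_R$ be the measure of $I_T$, and let $\cA_R$ be the set of $\gamma$ such that $\gamma(D\times I_{T_1})$ meets $B_R\times I_T$. These translates cover $B_R\times I_T$, which gives (i).

For $\gamma\in\cA_R$ there is $y\in D$ with $\gamma y\in B_R$ and $|f_\gamma(y)|\le2T$. If $x=\gamma y'\in B_{R^2}$ with $y'\in D'$, then $|f_\gamma(y')|\le5T$ by Lemma \ref{shear}. So $\gamma(D'\times I_{T_1})$ meets $\{x\}\times I_{6T}$ in a translate of $I_{T_1}$. Bounded multiplicity in $X$ gives (ii).
\end{proof}

\section{A semigroup of transverse elements}\label{secsemi}

\subsection{Weights and the big cell}

Fix a Cartan decomposition $H=K\exp(\fa^+)K$ with Cartan projection $\mu:H\to\fa^+$. Let $H^0=M\exp\fa$ be the centraliser of $\fa$, where $M\subset K$. Let $\Psi$ be the set of non-zero weights of $\fa$ on the Lie algebra $\fg$ of $G$. It contains the roots of $H$.

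A \emph{chamber} is a connected component of the complement in $\fa^+$ of the hyperplanes $\ker\alpha$, $\alpha\in\Psi$. Once a chamber is chosen, each $\alpha\in\Psi$ is positive or negative. We say that $a\in\fa$ is \emph{$\Lambda$-deep} if it lies in the chamber and $|\alpha(a)|\ge\Lambda$ for all $\alpha\in\Psi$.

The positive and the negative weights define unipotent subgroups $\bG^\pm=N^\pm\rtimes H^\pm$, where $H^\pm$ do not depend on the chamber. The centraliser of $\fa$ is $\bG^0=N^0\rtimes H^0$. The big cell $\Omega=H^-H^0H^+$ is Zariski open in $H$. Every $g\in\bG$ with $L(g)\in\Omega$ is uniquely a product
$$g=g^-g^0g^+,\qquad g^\pm\in\bG^\pm,\quad g^0\in\bG^0 .$$
We define $a(g)\in\fa$ by $L(g)^0\in M\exp a(g)$, and we put
$$\alpha(g)=\alpha(a(g)),\qquad \varphi(g)=-\sum_{\alpha<0}(\dim\fn_\alpha)\,\alpha(g).$$

Suppose that a subalgebra of $\fn$ is the direct sum of two subalgebras which are sums of weight spaces. Multiplication of the two corresponding subgroups is a polynomial map, unitriangular for the grading by the $\fn_i$. It is therefore a bijection onto the larger group and preserves Haar measure. At scale $R$, this map and its inverse depend polynomially on $1/R$, so the factors of an $O(R)$ element are $O(R)$. The same bound holds for factorisations of $\bG^-$. It also holds for $g^-,g^0,g^+$ when $g=O(R)$ and $L(g)$ stays in a compact subset of $\Omega$.

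The boxes and these decompositions make sense for any unipotent group on which $H$ acts. We shall also use them for $G=U\rtimes H$.

\subsection{The semigroup $\Sigma$}

Let $\cU^\pm\subset H^\pm$ be compact neighbourhoods of $1$ with $\cU^+\cU^-\subset\Omega$. Let $\Lambda$ be large in terms of $\cU^\pm$.

\begin{definition}
We denote by $\Sigma$ the set of $\gamma\in\Gamma$ such that $h=L(\gamma)$ satisfies the following conditions: $h\,\cU^-$ and $\cU^+h$ lie in $\Omega$; the sets $(h\,\cU^-)^-$ and $(\cU^+h)^+$ lie in the interiors of $\cU^-$ and $\cU^+$; and $a(h)$ is $\Lambda$-deep.
\end{definition}

For two such elements $h,h'$ we have $h^\pm\in\cU^\pm$ and
\begin{equation}\label{product}
(hh')^-=h^-\cdot h^0(h^+h'^-)^-(h^0)^{-1},\qquad (hh')^0=h^0\,(h^+h'^-)^0\,h'^0 .
\end{equation}
So $a(hh')=a(h)+a(h')+O(1)$, with a constant depending only on $\cU^\pm$. For large $\Lambda$ it follows that $\Sigma$ is a semigroup, and that for $\gamma_i\in\Sigma$ and $\alpha\in\Psi$
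\begin{equation}\label{additive}
\varphi(\gamma_1\cdots\gamma_k)=\sum_i\varphi(\gamma_i)+O(k),\qquad |\alpha(\gamma_1\cdots\gamma_k)|\ge\frac12\sum_i|\alpha(\gamma_i)| .
\end{equation}

We call $\gamma\in\Sigma$ an \emph{$R$-letter} if $\gamma B_R$ meets $B_R$.

\begin{lemma}\label{pingpong}
If $\tau\in\bG$ is a product of any number of $R$-letters, then $\tau^-$ and $\tau^+$ are $O(R)$.
\end{lemma}

\begin{proof}
We use the law at scale $C_0R$, for a large constant $C_0$. We show by induction on the length that the $N$-component of $\tau^-$ lies in the unit box. An $R$-letter can be written $\gamma=b\,n\,z\,n'\,d^{-1}$, where $b,d\in N$ have size $O(1/C_0)$ and $L(\gamma)=nzn'$ is the decomposition in $\Omega$. Then
$$(\gamma\tau)^-=\big(b\,n\,(zgz^{-1})\big)^-,\qquad g=(n'd^{-1}\tau^-)^- .$$
By the induction hypothesis, $g$ lies in a compact set independent of $R$, $C_0$ and $\Lambda$. Hence $zgz^{-1}$ is within $O(e^{-\Lambda})$ of the identity. The $N$-component of $(bng')^-$ is a continuous function of $b$, of $n\in\cU^-$, of $g'\in\bG^-$ and of the law, and it is trivial when $b=g'=1$. It therefore lies in the unit box when $C_0$ and $\Lambda$ are large. For $\tau^+$ we add letters on the right in the same way.
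\end{proof}

\begin{lemma}\label{finite}
Let $\cS\subset\Sigma$ be finite. Every product $\eta$ of $k$ elements of $\cS$ decomposes in $G$, and hence in $\bG$, as $\eta=\eta^-\,uz\,\eta^+$. Here $\eta^\pm$ are bounded, $z=L(\eta)^0$, and the exponential coordinates of $u\in U^0$ are bounded by a polynomial in $k$. The bounds depend only on $\cS$.
\end{lemma}

\begin{proof}
Lemma \ref{pingpong}, applied to $G$ with one large value of $R$, bounds $\eta^\pm$. The identity $(\gamma\tau)^0=(\gamma\tau^-)^0\tau^0$ then writes $\eta^0$ as a product of $k$ elements of a compact subset of $U^0\rtimes H^0$. As $H^0$ acts on $U^0$ through the compact group $M$, the element $u$ is a product of $k$ elements of a compact subset of the nilpotent group $U^0$.
\end{proof}

\begin{lemma}\label{dense}
If $\Sigma$ is not empty, then $L(\Sigma)$ is Zariski dense in $H$.
\end{lemma}

\begin{proof}
Let $h\in L(\Sigma)$. The sets $(h^m\cU^-)^-$ decrease to a point $x$ in the interior of $\cU^-$, and the sets $(\cU^+h^m)^+$ decrease to a point $y$ in the interior of $\cU^+$. Let $f\in L(\Gamma)$ satisfy the Zariski open condition $yfx\in\Omega$. Then $h^mfh^m=x_mz_my_m$, where $x_m\to x$ in $H^-$, $y_m\to y$ in $H^+$, and $z_m\in H^0$ is arbitrarily deep. So $h^mfh^m\in L(\Sigma)$ for large $m$. The Zariski closure of $L(\Sigma)$ is a group, and it contains all these $f$.
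\end{proof}

\subsection{Covering by elements of $\Sigma$}

Let $Y\subset H$ be compact. Zariski density and compactness give a finite set $F_Y\subset\Gamma$ and a compact set $\mathcal{C}_Y\subset\Omega$ such that
\begin{equation}\label{transverse}
\forall\,y,y'\in Y,\quad\exists\, f\in F_Y,\qquad yL(f)y'\in\mathcal{C}_Y .
\end{equation}

\begin{lemma}\label{regular}
For every $\Lambda'$ there is a finite set $F\subset\Gamma$ such that each $h\in H$ admits $f\in F$ with $|\alpha(\mu(hL(f)))|\ge\Lambda'$ for all $\alpha\in\Psi$.
\end{lemma}

\begin{proof}
An element of $H$ is \emph{loxodromic} if it is conjugate into $M\exp\lambda$ for some $\lambda$ in the interior of $\fa^+$. A Zariski dense subgroup contains a loxodromic element $s_0$ \cite{BL,Pra}. For $f$ in a non-empty Zariski open set, $s_0^mf$ is loxodromic for all large $m$, and $f$ lies in the Zariski closure of these elements. So the loxodromic elements of $L(\Gamma)$ are Zariski dense in $H$.

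For $\alpha\in\Psi$, the equation $\det(z|_{\fg_\alpha})^2=1$ defines a proper normal algebraic subgroup of the Zariski connected group $H^0$. Its $H$-conjugates form a set of dimension less than $\dim H$. We can therefore find $s\in\Gamma$ with $L(s)\in gM\exp(\lambda)g^{-1}$, $\lambda\in\fa^+$, and $\alpha(\lambda)\ne0$ for all $\alpha\in\Psi$.

Write $h=k\exp(a)k'$ with $a\in\fa^+$. By \eqref{transverse}, choose $f$ in a fixed finite set so that $k'L(f)g$ lies in a fixed compact subset of $\Omega$. Moving its factors in $H^-$ and $H^+$ outwards gives
$$\mu(hL(fs^m))=a+m\lambda+O(1),$$
uniformly in $h$ and $m\ge0$. Let $m$ range over $\#\Psi+1$ widely spaced values. Each $\alpha$ excludes at most one of them.
\end{proof}

\begin{proposition}\label{coverSigma}
After conjugating $\Gamma$ by an element of $K$, we can choose the chamber, $\cU^\pm$ and $\Lambda$ so that Proposition \ref{cover} holds with $\cA_R\subset\Sigma$ for an unbounded set of values of $R$.
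\end{proposition}

\begin{proof}
Let $\mathcal{C}=\mathcal{C}_K$. Choose $\cU^+$ with $\mathcal{C}^+$ in its interior. Then choose $\cU^-$ so small that $\cU^+\cU^-$ and $\mathcal{C}\,\cU^-$ lie in $\Omega$, and then $\Lambda$ large enough for every chamber. Consider
$$h=\kappa\exp(a)\,c\,\kappa^{-1},$$
where $c\in\mathcal{C}$, $a$ is $\Lambda'$-deep, and $\kappa$ lies in a neighbourhood $\mathcal{V}$ of $1$ in $K$. If $\mathcal{V}$ is small and $\Lambda'$ is large, then $(h\,\cU^-)^-$ is close to $1$, $(\cU^+h)^+$ is close to $c^+$, and $a(h)=a+O(1)$. So $h$ satisfies the conditions defining $\Sigma$.

By Lemma \ref{regular} and \eqref{transverse}, each $\gamma\in\Gamma$ admits $f$ in the finite set $F'=FF_K$ with
$$L(\gamma f)=k\exp(a)\,c\,k^{-1},$$
where $k\in K$, $c\in\mathcal{C}$, and $a$ is $\Lambda'$-deep in some chamber. Replace each $\gamma\in\cA_R$ by $\gamma f$, and $D$ by $F'^{-1}D$. This preserves (i) and (ii).

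Cover $K$ by finitely many sets $k_0\mathcal{V}$. For each $R$, one choice of $k_0$ and of the chamber accounts for a fixed proportion of the sum in (i), and we discard the other elements. The same choice occurs for an unbounded set of $R$. We conjugate by $k_0^{-1}$, which preserves the boxes.
\end{proof}

From now on $R$ is large and belongs to this set. In particular the elements of $\cA_R$ are $R$-letters.

\section{Counting words}\label{seccount}

\subsection{The packing inequality}

The \emph{deficit} of a non-empty finite set $E\subset\Sigma$ is
$$\Delta(E)=-\log\sum_{\gamma\in E}e^{-\varphi(\gamma)} .$$
We write $\cS^k$ for the set of products of $k$ elements of $\cS$, counted without multiplicity.

\begin{proposition}\label{packing}
For every finite $\cS\subset\Sigma$ we have $\Delta(\cS^k)\ge-O_{\cS}(\log k)$ as $k\to\infty$.
\end{proposition}

\begin{proof}
Let $Y\subset X=N\times Z$ be the product of $I_1$ with the exponential of the product of the unit balls of the weight spaces of $\fn$. Write $\eta\in\cS^k$ as in Lemma \ref{finite}. The set $Y_\eta=\eta^-u\,(zY\cap Y)$ has volume $\gg e^{-\varphi(\eta)}$, because $\eta^-$ and $u$ are unipotent and preserve volume. All the $Y_\eta$ lie in one set whose volume is polynomial in $k$. Moreover $Y_\eta\subset\eta\,(\eta^+)^{-1}Y$ with $\eta^+$ bounded, so the $Y_\eta$ have bounded multiplicity. We sum their volumes.
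\end{proof}

We call $E$ a \emph{packet} if the vectors $a(\gamma)$, $\gamma\in E$, lie in a single unit cube of $\fa$. If these vectors have size $O(k)$, then by pigeonhole $E$ contains a packet of deficit at most $\Delta(E)+O(\log k)$. The next lemma rests on the discreteness of the linear part.

\begin{lemma}\label{discrete}
There is a constant $C$ such that, for every packet $E$ and every $\eta\in\Sigma$, at most $C$ elements $h\in E$ satisfy $h^{-1}\eta\in\Sigma$. Consequently, for every finite $E'\subset\Sigma$,
$$\Delta(EE')\le\Delta(E)+\Delta(E')+O(1).$$
\end{lemma}

\begin{proof}
Let $a$ be a corner of the cube. By \eqref{product}, each such $h$ satisfies $L(h)\in L(\eta)^-\exp(a)\,Y$ for a fixed compact set $Y\subset H$. So two of them have $L(h_1^{-1}h_2)\in Y^{-1}Y$, which leaves a bounded number of possibilities. The inequality follows from \eqref{additive}.
\end{proof}

\subsection{Cheap weights}

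\begin{definition}
A negative weight $\alpha\in\Psi$ is \emph{cheap} if for every $\varepsilon>0$ there is a packet $E$ with
$$1+\max(\Delta(E),0)\le\varepsilon\min_{\gamma\in E}|\alpha(\gamma)| .$$
\end{definition}

Thus a negative weight $\alpha$ is not cheap exactly when
\begin{equation}\label{expensive}
|\alpha(\gamma)|\ll1+\max(\Delta(E),0)
\end{equation}
for all packets $E$ and all $\gamma\in E$.

Let $J$ be the set of cheap weights if one of them occurs in $\fn$, and let $J=\emptyset$ otherwise. In both cases, the negative weights of $\fn$ outside $J$ satisfy \eqref{expensive}. Let $\alpha,\beta\in\Psi\cup\{0\}$ with $\alpha+\beta\in\Psi$. The definition and \eqref{expensive} show that:
\begin{itemize}
\item if $\alpha\in J$ and $\beta$ is negative, then $\alpha+\beta\in J$;
\item if $\alpha,\beta\notin J$, then $\alpha+\beta\notin J$.
\end{itemize}
So the weights in $J$ and the other negative weights define subgroups $\bG^J$ and $\bG^s$ with $\bG^-=\bG^J\bG^s$. Let $N^J$ and $N^s$ be their intersections with $N$.

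All the weights outside $J$, including zero and the positive ones, define a subalgebra of the Lie algebra of $\bG$. It contains $\fa$, so it is self-normalising. Its normaliser $P$ in $\bG$ contains $\bG^s$, $\bG^0$ and $\bG^+$. Moreover $P\cap\bG^-=\bG^s$, since algebraic subgroups of unipotent groups are connected. With $W=P\cap N$ and $N^{\ge0}=N^0N^+$ we have
$$N=W\,N^J,\qquad W=N^{\ge0}N^s .$$
We split $\varphi=\varphi_J+\varphi_s$ and $Q=Q_J+Q_s+Q_{\ge0}$ accordingly. Note that $Q_J\ge1$ if $J\neq\emptyset$.

\begin{lemma}\label{prefix}
Suppose that $J\ne\emptyset$. For large $R$ there is a packet $E_R$, consisting of products of $R$-letters, with $\Delta(E_R)\le\frac12\log R$ and the following property. Let $c\in\cU^+D^{-1}$. Let $\tau=1$, or $\tau=h\tau'$ with $h\in E_R$ and $\tau'$ a product of $R$-letters. Then in $\bG$
\begin{equation}\label{tail}
(c\tau)^-=g_Jg_s,\qquad g_J\in\bG^J,\ g_J=O(1),\qquad g_s\in\bG^s,\ g_s=O(R).
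\end{equation}
\end{lemma}

\begin{proof}
Fix $A$ so that $O(R)$ elements of $\bG^-$ have exponential coordinates of size $O(R^{A-1})$. For each $\alpha\in J$ take a packet $E_\alpha$ as in the definition of cheapness, and put $\ell_\alpha=\min_{E_\alpha}|\alpha|$. Form the product over $\alpha\in J$ of $\lceil 2A\log R/\ell_\alpha\rceil$ copies of $E_\alpha$. By \eqref{additive}, its elements satisfy $\alpha(h)\le-A\log R$ for all $\alpha\in J$. By Lemma \ref{discrete}, its deficit is at most $C\varepsilon\log R+O_\varepsilon(1)$, with $C$ independent of $\varepsilon$. Passing to a packet adds $O_\varepsilon(\log\log R)$. We fix $\varepsilon$ small and obtain $E_R$.

Since $(c\tau)^-=(c\tau^-)^-$ is $O(R)$ by Lemma \ref{pingpong}, it remains to bound $g_J$ when $\tau=h\tau'$. Write $(h^+\tau'^-)^-=g'_Jg'_s$, with both factors $O(R)$. Then
$$\tau^-=h^-x_Jx_s,\qquad x_J=h^0g'_J(h^0)^{-1}\in\bG^J,\qquad x_s=h^0g'_s(h^0)^{-1}\in\bG^s .$$
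By Lemma \ref{finite}, $h^\pm$ are bounded and the $N$-component of $h^0$ is $O(R)$. The choice of $A$ shows that $x_J\to1$ uniformly as $R\to\infty$. So $y=ch^-x_J$ is bounded, and $L(y)$ stays in a compact subset of $\Omega$. Hence $y=y_Jp$ with $y_J\in\bG^J$ bounded and $p\in P$. Finally $(c\tau)^-=y_J\,(px_s)^-$, and $(px_s)^-\in P\cap\bG^-=\bG^s$.
\end{proof}

If $J=\emptyset$, we put $E_R=\{1\}$ and $\Delta(E_R)=0$. Then \eqref{tail} holds by Lemma \ref{pingpong}.

\subsection{The number of factorisations}

For $\gamma\in\Sigma$, let $\sigma(\gamma)$ be the vector of the integers $\lfloor|\alpha(\gamma)|\rfloor$, where $\alpha$ runs over the negative weights of $\fn$ outside $J$. Put
$$\cA_{R,\sigma}=\{\gamma\in\cA_R\mid\sigma(\gamma)=\sigma\},\qquad v(\gamma)=\vol(\gamma D\cap B_R).$$
The main estimate says that the possible first letters of a given word all accumulate along one submanifold of $N$, whose area bounds their total weight.

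\begin{proposition}\label{chain}
Fix $\sigma$ and $\eta\in\Sigma$. Let $\mathcal{B}$ be the set of $\gamma\in\cA_{R,\sigma}$ such that $\eta=\gamma\tau$, with $\tau$ as in Lemma \ref{prefix}. Then, uniformly in $\sigma$ and $\eta$,
$$\sum_{\gamma\in\mathcal{B}}e^{\varphi(\gamma)}v(\gamma)\ll m_R\,R^{Q-Q_J}.$$
\end{proposition}

\begin{proof}
We may suppose that $\mathcal{B}$ is not empty. Then $\eta^-=O(R)$ by Lemma \ref{pingpong}.

\smallskip\noindent\underline{First step: a normal form.} Let $\gamma\in\mathcal{B}$. As $\gamma D$ meets $B_R$, we can write $\gamma=b\,n\,z\,c$ with $b\in B_R$, $n=L(\gamma)^-$, $z=L(\gamma)^0$ and $c\in\cU^+D^{-1}$. With the notation \eqref{tail}, the element
$$q=(\eta^-)^{-1}\,b\,n\,z\,g_Jg_s$$
belongs to $\bG^0\bG^+$. Its linear part lies in $H^-z\cap H^0H^+=\{z\}$. So $q=wz$ with $w\in N^{\ge0}$. Write $g_s^{-1}=y\,L(g_s)^{-1}$ with $y\in N^s\cap B_{CR}$. Then
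$$\gamma=\eta^-\,\theta_\gamma\,\kappa_\gamma,\qquad \theta_\gamma=wzy,\qquad \kappa_\gamma=L(g_s)^{-1}g_J^{-1}c=O(1).$$
The map $\theta_\gamma:x\mapsto w\cdot z(yx)$ preserves the subset $W$ of $N$.

\smallskip\noindent\underline{Second step: from volume to area.} Choose compact sets $D_W\subset W$ and $D_J\subset N^J$, independent of $R$ and $\gamma$, with $\kappa_\gamma D\subset D_WD_J$. Then
$$(\eta^-)^{-1}(\gamma D\cap B_R)\subset\big(\theta_\gamma(D_W)\cdot z(D_J)\big)\cap B_{CR}.$$
The $W$-factor of an element of $B_{CR}$ lies in some $B_{C'R}$. Put $W_\gamma=\theta_\gamma(D_W)\cap B_{C'R}$. Since $\eta^-$ preserves volume,
\begin{equation}\label{area}
v(\gamma)\ll e^{-\varphi_J(\gamma)}\vol_W(W_\gamma).
\end{equation}

\smallskip\noindent\underline{Third step: packing in $W$.} We have $\eta^-W_\gamma\subset\gamma\kappa_\gamma^{-1}D_W\cap B_{R^2}$, and the sets $\kappa_\gamma^{-1}D_W$ lie in a fixed compact set. By Proposition \ref{cover} (ii), the sets $W_\gamma$ have multiplicity $O(m_R)$.

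On the other hand $yD_W\subset N^{\ge0}\cdot(N^s\cap B_{CR})$, so that
$$\theta_\gamma(D_W)\subset N^{\ge0}\cdot z(N^s\cap B_{CR}).$$
As $\sigma(\gamma)=\sigma$, the sets $z(N^s\cap B_{CR})$ lie in a single set $Y_\sigma\subset N^s$ of volume $\ll e^{-\varphi_s(\gamma)}R^{Q_s}$. The numbers $\varphi_s(\gamma)$ are constant on $\mathcal{B}$ up to $O(1)$. Thus all the $W_\gamma$ lie in $(N^{\ge0}\cap B_{C''R})\,Y_\sigma$, and
$$\sum_{\gamma\in\mathcal{B}}e^{\varphi_s(\gamma)}\vol_W(W_\gamma)\ll m_R\,R^{Q_{\ge0}+Q_s}.$$
Together with \eqref{area}, this proves the proposition.
\end{proof}

\section{Proof of the main results}\label{secproof}

\subsection{Elements with bounded contraction}

\begin{lemma}\label{proper}
For every $C_1$, only finitely many $\gamma\in\Sigma$ satisfy $\varphi(\gamma)\le C_1$.
\end{lemma}

\begin{proof}
Suppose that $(\gamma_j)$ is an infinite sequence of distinct such elements. It goes to infinity in $S$. So, along a subsequence, $\alpha(\gamma_j)\to\infty$ for some simple root $\alpha$. Let $P_\alpha\supset H^0H^+$ be the maximal parabolic subgroup whose Levi factor omits $\alpha$, and let $\mathcal{O}$ be the image of $\cU^-$ in $H/P_\alpha$. The semigroup $\Sigma$ maps $\mathcal{O}$ into itself, and the diameter of $\gamma_j\mathcal{O}$ tends to zero. We may assume that $\gamma_j\mathcal{O}$ converges to a point $\xi\in\mathcal{O}$.

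By Lemma \ref{dense} there is $g\in\Sigma$ with $g\xi\ne\xi$. For each $j$, the points $\gamma_j\xi$ and $\gamma_jg\xi$ are distinct, and both tend to $\xi$. Together they therefore take infinitely many values. So for any $m$ we find $x_1,\dots,x_m\in\Sigma$ such that the points $x_i\xi$ are distinct and $\varphi(x_i)$ is bounded independently of $m$.

Take $j$ so large that the sets $x_i\gamma_j\mathcal{O}$ are disjoint, and put $\cS=\{x_1\gamma_j,\dots,x_m\gamma_j\}$. Then $\cS^k$ has $m^k$ elements. By \eqref{additive}, $\Delta(\cS^k)\le k(C-\log m)$ with $C$ independent of $m$. For large $m$ this contradicts Proposition \ref{packing}.
\end{proof}

\subsection{Proof of Theorem \ref{main} and of Corollary \ref{cor}}

\begin{proof}[Proof of Proposition \ref{core}]
Let $r=\#\Psi+1$, so that $\sum_\sigma(1+|\sigma|)^{-r}$ converges. By Proposition \ref{coverSigma} there is $\sigma=\sigma_R$ with
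\begin{equation}\label{mass}
\sum_{\gamma\in\cA_{R,\sigma}}v(\gamma)\gg m_RR^Q(1+|\sigma|)^{-r}.
\end{equation}
Put $\cS=E_R\,\cA_{R,\sigma}$. Fix $\eta\in\cS^k$ and consider its factorisations $\eta=h_1\gamma_1\cdots h_k\gamma_k$, with $h_i\in E_R$ and $\gamma_i\in\cA_{R,\sigma}$. Lemma \ref{discrete} leaves a bounded number of choices for $h_1$. For each of them, Proposition \ref{chain} applies to $h_1^{-1}\eta$ and controls the choices of $\gamma_1$. By induction on $k$,
$$\sum_{\text{factorisations of }\eta}\ \prod_{i=1}^k e^{\varphi(\gamma_i)}v(\gamma_i)\le\big(Cm_RR^{Q-Q_J}\big)^k .$$
Multiply by $e^{-\varphi(\eta)}$ and sum over $\eta\in\cS^k$. Using \eqref{additive}, we get
$$\Big(C^{-1}e^{-\Delta(E_R)}\sum_{\gamma\in\cA_{R,\sigma}}v(\gamma)\Big)^k\le\big(Cm_RR^{Q-Q_J}\big)^k\,e^{-\Delta(\cS^k)} .$$
In view of \eqref{mass}, this gives $\Delta(\cS^k)\le k\delta$, where
\begin{equation}\label{delta}
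\delta=\Delta(E_R)-Q_J\log R+r\log(1+|\sigma|)+C .
\end{equation}

We let $k\to\infty$ with $R$ fixed. Proposition \ref{packing} gives $\delta\ge0$. Moreover $\cS^k$ contains a packet of deficit at most $k\delta+O_{\cS}(\log k)$. By \eqref{additive}, its elements satisfy $|\alpha(\eta)|\ge k\sigma_\alpha/2$ for each coordinate $\sigma_\alpha$ of $\sigma$. Then \eqref{expensive} gives $|\sigma|\le C'\delta$, with $C'$ independent of $R$. Substituting in \eqref{delta},
$$\delta-r\log(1+C'\delta)\le\Delta(E_R)-Q_J\log R+C .$$
The left-hand side is bounded below for $\delta\ge0$, and it tends to infinity with $\delta$.

If $J\ne\emptyset$, the right-hand side is at most $C-\frac12\log R$. This is absurd for large $R$.

If $J=\emptyset$, the right-hand side is constant. So $\delta$ and $\sigma_R$ are bounded. In this case $\sigma$ records all the negative weights of $\fn$, so $\varphi$ is bounded on the union of the sets $\cA_{R,\sigma_R}$. By Lemma \ref{proper} this union is finite, and the left-hand side of \eqref{mass} is bounded. This forces $Q=0$. Then $X=Z$, and $H$ acts trivially on $X$. Since the action is faithful and $S$ is not compact, this is again absurd.
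\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor}]
Here $N$ is the group in the statement. Let $G=U\rtimes H$ be the Zariski closure of $\Gamma$ in $\Aff(N)$. By the conjugacy of maximal reductive subgroups, we may conjugate by a translation so that $H$ fixes $1\in N$. This does not change the linear parts. The orbit $G\cdot1=U\cdot1$ is closed and contractible. A torsion-free subgroup of finite index in $\Gamma$ acts freely and cocompactly both on this orbit and on $N$. Comparing cohomological dimensions gives $U\cdot1=N$.

The linear part of $U$ is a unipotent normal subgroup of the linear part of $G$, so it acts trivially on $\fn/\R e$. It also fixes $e$. It therefore consists of automorphisms $x\mapsto x\,\ell(x)$, where $\ell:N\to\exp(\R e)$ is a homomorphism which is trivial on $\exp(\R e)$. These automorphisms commute with each other, and their commutators with translations lie in $\exp(\R e)$. Hence $[U,U_0]$ lies in $Z=U\cap\exp(\R e)$, which is central in $G$. Theorem \ref{main} applies.
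\end{proof}

\subsection{Examples and limits of the method}

\textbf{Example:} Let $H\subset\mathrm{GL}(V)$ be a reductive algebraic group whose semisimple part is non-trivial. Consider the transformations
$$(x,t)\mapsto(hx+v,\ t+\ell(x)+c),\qquad h\in H,\ v\in V,\ \ell\in V^*,\ c\in\R$$
of $V\times\R$. By Corollary \ref{cor}, no group of such transformations with Zariski dense image in $H$ is crystallographic. One may take for $H$ any product of groups $\mathrm{SO}(q+1,q)$ with $q$ odd and of groups $\mathrm{GL}_m(\R)$, acting on any representation $V$. The orthogonal groups just mentioned do occur as Zariski closures of linear parts of proper affine actions \cite{AMSso}.

\medskip\noindent\textbf{Remark:} The proof falls short of the full conjecture at a precise place. The hypothesis on $[U,U_0]$ gives a quotient $N$ of $X$ with reductive isotropy and central fibre $Z$. The condition $\dim Z\le1$ is then used only in Lemma \ref{shear}, where a long segment of $Z$ starting at a small height must, once extended backwards, pass through the origin. In higher dimension such a segment may miss every fixed compact set, and we have no substitute for Proposition \ref{cover} (ii).

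\end{document}
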